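\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\op}{\mathrm{op}}

\title{Garland's method with $L^1$ and trace class coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a local spectral gap forces cohomology to vanish, in any given degree, with coefficients in $L^1$, in the trace class, and more generally in the predual of any von Neumann algebra. The required gap depends only on the degree, and it serves all commutative and non-commutative $L^p$ spaces with $1\le p\le 2$ at once. In the earlier Banach versions of Garland's method for higher degrees, the hypothesis degenerates as $p\to1$.

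We deduce a Cheeger inequality over $\mathbb R$ in every degree for local spectral expanders, a criterion for group stability in the trace norm, and fixed point theorems for actions on preduals and on acyclic complexes.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $X$ is a connected, locally finite, pure $n$-dimensional simplicial complex, and $\Gamma$ is a discrete group acting on it properly and cocompactly. Garland's method \cite{Gar,BS} turns a spectral gap in the links of $X$ into vanishing of the equivariant cohomology $H^k(X,\pi)$ for unitary representations $\pi$. Banach versions were developed by Nowak \cite{Now}, by de Laat and de la Salle \cite{LS} in degree one, and by Oppenheim \cite{Opp} in all degrees.

The work closest to ours is \cite{Opp}. Let $A_\tau$ be the random walk on the link of a $(k-1)$-simplex $\tau$, and let $M_\tau$ be the projection onto the constants. Oppenheim proves that $H^k(X,\pi)=0$ for every isometric representation on a reflexive space $E$, provided that all the operators $(A_\tau-M_\tau)\otimes\mathrm{id}_E$ have norm less than $\frac1{k+1}$. For $L^p$ spaces with $1<p\le2$ this is guaranteed when the links are two-sided $\lambda$-expanders with
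\[
\lambda<(2k+2)^{-\frac{p}{2(p-1)}}.
\]
The bound tends to $0$ as $p\to1$. At $p=1$ the operator norm condition itself fails. Indeed, for $f(v)=\delta_v\in\ell^1$, the vector $(A_\tau-M_\tau)f(v)$ has norm close to $2$ whenever the neighbours of $v$ form a small part of the link.

The case $p=1$ is the one related to isoperimetry, to actions on complexes and to the trace norm. In degree one, property (T) implies the fixed point property for commutative $L^1$ spaces \cite{BFGM,BGM}, and Bader and Sauer \cite{BSa} derived waist inequalities from this. That implication rests on the $L^1$ metric being of negative type, which is false for the trace norm and gives no information in higher degrees. For lattices in simple algebraic groups, $L^1$ vanishing below the rank was recently obtained by Bader, Bader, Bader and Sauer \cite{BBBS} using the structure of the ambient group. We show that a local spectral gap alone is enough.

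\subsection{A local criterion for $1\le p\le2$}

Banach spaces and linear maps are complex, and $L^p(\M)$ is the non-commutative $L^p$ space of a von Neumann algebra $\M$. Thus $L^1(\M)$ is the predual of $\M$.

\begin{theorem}\label{main}
There are constants $\lambda_k>0$ and $\lambda_n'>0$, depending only on their indices, with the following property. Let $1\le k\le n-1$, and assume one of the following.
\begin{enumerate}
\item[(a)] The one-skeleton of the link of each $(k-1)$-simplex is a two-sided $\lambda_k$-expander.
\item[(b)] The complex $X$ is $(n+1)$-partite, $\Gamma$ preserves types, all links of dimension at least $1$ are connected, and all one-dimensional links are one-sided $\lambda_n'$-expanders.
\end{enumerate}
Then $H^k(X,\pi)=0$ for every $1\le p\le2$, every von Neumann algebra $\M$, and every isometric representation $\pi$ of $\Gamma$ on $L^p(\M)$.
\end{theorem}

One may take $\lambda_k=2^{-2400(k+1)^3}$. We have not optimized this constant. What matters is that it does not depend on $p$ or on the size of the links. Exponents $2<p\le c_k\log(1/\lambda)$ are covered, for two-sided $\lambda$-expanding links, by \cite{Opp}.

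Here is the idea. Garland's identity writes a cocycle as $\phi=dh\phi+T\phi$, with $T$ small in $L^2$. It need not be small in $L^1$, because $T\phi$ can be spread thinly over a huge support. We therefore keep only the large singular values of $h\phi$. Since $d$ increases normalized ranks by a bounded factor, the new error has controlled rank, and its $L^1$ norm can be estimated. This works for cochains whose singular values lie in a bounded range of scales. A general cocycle is an average of sums of such cochains, and these are almost closed. The resulting primitive depends non-linearly on $\phi$. The decomposition by scales is in the spirit of real interpolation.

\subsection{Application to Cheeger inequalities}

For a finite complex, let $\|\phi\|_1$ be the expectation of $|\phi(\sigma)|$, where $\sigma$ is a random face, of the appropriate dimension, of a uniformly chosen $n$-simplex.

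\begin{corollary}\label{cheeger}
If $X$ is finite and satisfies \textup{(a)}, then every $\phi\in C^k(X,\mathbb R)$ satisfies
\[
\min_{\beta\in C^{k-1}(X,\mathbb R)}\|\phi-d\beta\|_1\le 8(k+1)\,\|d\phi\|_1 .
\]
Under \textup{(b)} the same holds with a constant depending only on $n$.
\end{corollary}

Over $\mathbb F_2$, spectral expansion does not imply coboundary expansion \cite{GW}, and the local-to-global theorem of Evra and Kaufman \cite{EK} assumes that the links are already coboundary expanders. Corollary \ref{cheeger} has no such assumption.

\subsection{Application to fixed point properties}

In the triangular model at density $\delta$, a random group has $m$ generators and $\lfloor(2m-1)^{3\delta}\rfloor$ random cyclically reduced relators of length $3$.

\begin{corollary}\label{random}
Fix $\delta>\frac13$. With probability tending to $1$ as $m\to\infty$, a random group in this model has the following property: for all $1\le p\le2$ and all $\M$, each of its affine isometric actions on $L^p(\M)$ has a fixed point.
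\end{corollary}

The results of \cite{LS,Opp} give this for $p\ge1+C/\log m$. The next consequence follows from $\ell^1$ vanishing in the way that \cite{BBBS} deduces Farb's conjecture for lattices.

\begin{corollary}\label{farb}
Let $1\le k\le n-1$. Assume \textup{(b)}, or assume \textup{(a)} in each of the degrees $1,\dots,k$. Then every simplicial action of $\Gamma$ on an $\mathbb R$-acyclic complex of dimension at most $k$ has a finite orbit.
\end{corollary}

\subsection{Application to group stability}

A finitely presented group $\langle S\mid R\rangle$ is \emph{$p$-norm stable} if for every $\varepsilon>0$ there is $\eta>0$ such that the following holds in all dimensions $N$. Any map $S\to U(N)$ that satisfies the relations up to $\eta$, in the unnormalized Schatten $p$-norm, is $\varepsilon$-close in that norm to a map that satisfies them exactly.

\begin{corollary}\label{stable}
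Let $X$ be simply connected, with $n\ge3$. Assume \textup{(a)} with $k=2$, or assume \textup{(b)}. Then $\Gamma$ is $p$-norm stable for every $1\le p\le2$. In particular, it is stable in the trace norm.
\end{corollary}

This applies to the fundamental group of any finite complex with such links. It also applies to type-preserving cocompact lattices on sufficiently thick affine buildings of dimension at least $3$. Stability was derived from vanishing of $H^2$ in \cite{DGLT} for $p=2$, and in \cite{LO,Opp} for $1<p<\infty$. Groups that are not approximable in the trace norm were found by a different route in \cite{BGLW}.

\medskip
\noindent\textbf{Organization.}
Section \ref{prelim} collects background. Section \ref{coho} shows that an approximate contracting homotopy implies $L^p$ vanishing, and its main step is Proposition \ref{key}. Section \ref{local} builds such homotopies from the links and proves the corollaries.

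\section{Preliminaries}\label{prelim}

\subsection{Weighted complexes and their links}

Let $\Sigma(j)$ be the set of ordered $j$-simplices. For $\sigma\in\Sigma(j)$, let $m(\sigma)$ be the number of elements of $\Sigma(n)$ that begin with $\sigma$. We write $\sigma_i$ for $\sigma$ with its $i$-th vertex removed, and $v\sigma$ for concatenation. For $j<n$ the numbers $m(v\sigma)/m(\sigma)$ form a probability measure on the vertices $v$ of the link of $\sigma$. We denote its expectation by $\mathbb E_{v|\sigma}$.

For a $\Gamma$-invariant function $F$ on $\Sigma(j)$, put
\[
\int F=\sum_{\sigma\in\Gamma\backslash\Sigma(j)}\frac{m(\sigma)}{|\Gamma_\sigma|}F(\sigma).
\]
This integral is invariant under permutations of the vertices, and by \cite[Lemma 1.3]{BS},
\begin{equation}\label{fubini}
\int_{\Sigma(j+1)}F=\int_{\sigma\in\Sigma(j)}\mathbb E_{v|\sigma}F(v\sigma).
\end{equation}

For a function $f$ on the vertices of the link of $\tau$, let
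\[
A_\tau f(u)=\mathbb E_{v|u\tau}f(v),\qquad M_\tau f=\mathbb E_{v|\tau}f(v).
\]
The link is a \emph{two-sided $\lambda$-expander} if $\|A_\tau-M_\tau\|\le\lambda$ on the weighted $\ell^2$ space. It is a \emph{one-sided $\lambda$-expander} if $A_\tau-M_\tau\le\lambda$. Both bounds extend to functions with values in a Hilbert space.

\subsection{Singular values}

Let $\N$ be a von Neumann algebra with a normal faithful semifinite trace $\Tr$. For a measurable operator $x$, let $\rk x$ be the trace of the support of $|x|$. Put
\[
\mu_s(x)=\inf\{\|x-y\|_\infty:\rk y\le s\},\qquad x_I=x\,\one_I(|x|),
\]
where $s>0$ and $I$ is an interval. For non-increasing functions $f,g\ge0$ on $(0,\infty)$, write $f\prec g$ if $\int_0^tf\le\int_0^tg$ for all $t$. This implies $\|f\|_p\le\|g\|_p$ for $p\ge1$. We use the following standard facts, see \cite{FK}.

\begin{enumerate}
\item[(S1)] The rank is subadditive, and $\mu_{s+t}(x+y)\le\mu_s(x)+\mu_t(y)$. Also $\|x\|_p=\|\mu(x)\|_p$, and $\mu_s(x)=0$ for $s\ge\rk x$.
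\item[(S2)] $\rk x_{(\mu_s(x),\infty)}\le s$.
\item[(S3)] $\int_0^t\mu(x)=\min\{\|y\|_1+t\|x-y\|_\infty\}$. If $x=u|x|$ is the polar decomposition, the minimum is attained at $y=u(|x|-\mu_t(x))_+$. In particular $\mu(x+y)\prec\mu(x)+\mu(y)$.
\end{enumerate}

Applying (S3) with $\min(t,R)$ in place of $t$ gives
\begin{equation}\label{rankcut}
y=\sum_iy_i,\quad\rk y\le R\quad\Longrightarrow\quad\mu(y)\prec\sum_i\mu(y_i)\one_{(0,R)}.
\end{equation}

\subsection{Non-commutative $L^p$ spaces and their isometries}\label{haagerup}

We use Haagerup's construction \cite{Ter}. A von Neumann algebra $\M$ lies in its core $\N$, which is semifinite with a canonical trace $\Tr$. Every action on $\M$ by automorphisms extends canonically to a trace-preserving action on $\N$ \cite{FT}. For $1\le p<\infty$, the space $L^p(\M)$ is an invariant linear space of $\Tr$-measurable operators, and
\begin{equation}\label{homog}
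\Tr\one_{(t,\infty)}(|x|)=t^{-p}\|x\|_{L^p(\M)}^p\qquad(x\in L^p(\M),\ t>0).
\end{equation}
Its dual is $L^{p'}(\M)$, where $\frac1p+\frac1{p'}=1$ and $L^\infty(\M)=\M$. The pairing is $\tr(y^*x)$, with $\tr$ denoting Haagerup's functional. For $p>1$, the norming functional of $x=u|x|\ne0$ is unique and is a positive multiple of $u|x|^{p-1}$. Passing to a trace-preserving extension to study isometric actions is an idea used in \cite{MS}.

For $x\in L^p(\M)$ and $R>1$, define
\[
[x]_R=x_{(1,R^{1/p}]}\in L^p(\N,\Tr).
\]

\begin{lemma}\label{trunc}
We have $\|[x]_R\|_p=(\log R)^{1/p}\|x\|_{L^p(\M)}$. If $\sum_ic_ix_i=0$ is a finite linear relation in $L^p(\M)$, then $\|\sum_ic_i[x_i]_R\|_p$ is bounded independently of $R$.
\end{lemma}

\begin{proof}
The first claim follows by integrating \eqref{homog}. For the second, put $y=\sum c_i[x_i]_R$, $c=\sum|c_i|$ and $a=\sum\|x_i\|^p$. Then $\rk y\le a$ and $\|y\|_\infty\le cR^{1/p}$. The relation gives
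\[
y=-\sum c_i(x_i)_{[0,1]}-\sum c_i(x_i)_{(R^{1/p},\infty)},
\]
so $\mu_s(y)\le c$ for $s\ge a/R$. Hence $\|y\|_p^p\le2ac^p$.
\end{proof}

The following description of isometries is due to Kadison \cite{Kad} for $p=1$, by duality, and to Sherman \cite{She} for $p>1$. If $p\ne2$, every surjective isometry of $L^p(\M)$ has the form
\[
\omega^{1/p}\mapsto w\,(\omega\circ J^{-1})^{1/p}\qquad(\omega\in\M_*^+),
\]
with $w\in\M$ unitary and $J$ a Jordan $*$-automorphism of $\M$. Moreover, there is a central projection $z$ such that $J$ is multiplicative on $z\M$ and anti-multiplicative on $(1-z)\M$.

\begin{lemma}\label{auto}
Let $1\le p<2$. Every isometric representation $\pi$ of $\Gamma$ on $L^p(\M)$ is isomorphic to a direct summand of a representation on some $L^p(\widetilde\M)$ induced by an action on $\widetilde\M$ by automorphisms.
\end{lemma}

\begin{proof}
Jordan automorphisms preserve the largest abelian central summand. So we may assume that $\M$ is abelian or has no abelian summand.

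Suppose that it has no abelian summand. Put $\widehat\M=\M\oplus\M^{\op}$ and $\widetilde\M=M_2(\widehat\M)$. Identify $L^p(\M)$ with
\[
E=\{e_{12}\otimes(x,x^{\op}):x\in L^p(\M)\}\subset L^p(\widetilde\M).
\]
Given $w,J,z$ as above, the formula
\[
\widehat J(x,y^{\op})=\big(J(zx+(1-z)y),\ J(zy+(1-z)x)^{\op}\big)
\]
defines an automorphism of $\widehat\M$. Apply it entrywise, and then conjugate by $\operatorname{diag}\big((w,1),(1,w^{\op})^*\big)$. The resulting automorphism of $\widetilde\M$ fixes $e_{11}\otimes1$ and induces the given isometry on $E$.

Such an extension is unique. Indeed, an automorphism that fixes $E$ pointwise fixes the polar parts of its elements. By weak$^*$ density it fixes $e_{12}\otimes(x,x^{\op})$ for all $x\in\M$. The von Neumann algebra generated by the pairs $(x,x^{\op})$ contains all $(0,(xy-yx)^{\op})$, and hence the ideal of $0\oplus\M^{\op}$ that they generate. As there is no abelian summand, it equals $\widehat\M$. So the automorphism is trivial.

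By uniqueness, the extensions $g_\gamma$ of the isometries $\pi(\gamma)$ form an action. Let $\Theta$ be the anti-automorphism of $\widetilde\M$ that reflects matrices in the anti-diagonal and applies $(x,y^{\op})\mapsto(y,x^{\op})$ to the entries. It fixes $E$ pointwise, so uniqueness gives $\Theta g_\gamma\Theta=g_\gamma$. Taking the $(1,2)$ corner and then applying $\frac12(1+\Theta)$ is therefore an equivariant projection onto $E$.

If $\M$ is abelian, use $\widetilde\M=M_2(\M)$, its $(1,2)$ corner, and conjugation by $\operatorname{diag}(w,1)$ in the same way.
\end{proof}

\section{Equivariant cohomology}\label{coho}

Let $\pi$ be an isometric representation of $\Gamma$ on a Banach space $E$. Denote by $C^j(E)$ the space of alternating equivariant maps $\Sigma(j)\to E$. The cohomology $H^*(X,\pi)$ is that of the differential
\[
d\phi(\sigma)=\sum_i(-1)^i\phi(\sigma_i).
\]
Put $\|\phi\|_q=(\int\|\phi(\sigma)\|_E^q)^{1/q}$, with the supremum when $q=\infty$. By \eqref{fubini}, $d$ has norm at most $j+2$ on $C^j(E)$.

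The space $C^j(E)$ is the range of a contractive projection in a finite weighted $\ell^q$ sum of copies of $E$. The projection averages over the finite stabilizers and then antisymmetrizes. Hence the dual of $(C^j(E),\|\cdot\|_q)$ is $(C^j(E^*),\|\cdot\|_{q'})$, isometrically. Define
\[
\partial\psi(\tau)=\mathbb E_{v|\tau}\psi(v\tau).
\]
By \eqref{fubini}, $\partial$ is a contraction for every $q$, and
\begin{equation}\label{adjoint}
\int\langle\psi,d\beta\rangle=(k+1)\int\langle\partial\psi,\beta\rangle\qquad(\psi\in C^k(E^*),\ \beta\in C^{k-1}(E)).
\end{equation}

The next lemma takes the place of Nowak's criterion \cite{Now}, and it does not need reflexivity. Functionals are taken real-linear.

\begin{lemma}\label{ekeland}
Fix one of the norms $\|\cdot\|_q$ on cochains. If $H^k(X,\pi)\ne0$, then for every $\eta>0$ there are a cocycle $\phi\in C^k(E)$ and a functional $\Lambda$ on $C^k(E)$ such that
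\[
\|\phi\|=\|\Lambda\|=\Lambda(\phi)=1,\qquad\|\Lambda\circ d\|\le\eta.
\]
\end{lemma}

\begin{proof}
Let $\alpha$ be a cocycle that is not a coboundary. Apply Ekeland's variational principle \cite{Eke} to $\beta\mapsto\|\alpha-d\beta\|$. It gives $\phi=\alpha-d\beta_0\neq0$ with $\|\phi-d\beta\|+\eta\|\beta\|\ge\|\phi\|$ for all $\beta$. Rescale so that $\|\phi\|=1$. The seminorm
\[
\nu(x)=\inf_\beta\big(\|x-d\beta\|+\eta\|\beta\|\big)
\]
satisfies $\nu(\phi)=1$. By the Hahn--Banach theorem there is $\Lambda\le\nu$ with $\Lambda(\phi)=1$.
\end{proof}

\begin{definition}
Let $K\ge k+2$ be an integer. A \emph{$(K,\varepsilon)$-homotopy in degree $k$} consists of linear maps $h:C^j(E)\to C^{j-1}(E)$ for $j=k,k+1$. Each value of $h\phi$ must be a finite linear combination of values of $\phi$, with coefficients independent of $(E,\pi)$. Writing $T=1-dh-hd$ on $C^k(E)$, we require the following.
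\begin{enumerate}
\item For every $(E,\pi)$, the maps $h$ have norm at most $K$ for $\|\cdot\|_1$ and for $\|\cdot\|_\infty$, and $T$ has norm at most $K$ for $\|\cdot\|_\infty$.
\item If $E$ is a Hilbert space, then $T$ has norm at most $\varepsilon$ for $\|\cdot\|_2$.
\end{enumerate}
\end{definition}

For the rest of this section, set
\[
N=96K^3,\qquad L=2^N,
\]
and \emph{assume that a $(K,L^{-3})$-homotopy in degree $k$ is given}.

\subsection{Trace-preserving actions}

Let $\Gamma$ act on $(\N,\Tr)$ by trace-preserving automorphisms. We regard an $\N$-valued $j$-cochain as an element of the algebra $\bigoplus_{\Gamma\backslash\Sigma(j)}\N$, with trace $\int\Tr$. This defines its rank, its singular values and its norms $\|\cdot\|_p$. The last of these agree with the norms $\|\cdot\|_p$ on $C^j(L^p(\N))$.

We need three observations. First, the maps $u|x|\mapsto uf(|x|)$ are odd and commute with automorphisms, so they send cochains to cochains. Second, subadditivity of the rank and \eqref{fubini} give, in degrees at most $k$,
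\begin{equation}\label{rankd}
\rk d\phi\le K\rk\phi.
\end{equation}
Third, the optimal decomposition in (S3) consists of cochains, so
\begin{equation}\label{hmaj}
\mu(h\phi)\prec K\mu(\phi).
\end{equation}

Call $\phi$ \emph{simple} if it has finite rank and $|\phi|$ has finite spectrum. By the first observation, simple cochains are dense in $C^k(L^p(\N))$ for $p<\infty$.

\begin{proposition}\label{key}
For every simple $k$-cochain $\phi$ there is a $(k-1)$-cochain $\beta$ such that, for all $1\le p\le2$,
\[
\|\beta\|_p\le L^2\|\phi\|_p,\qquad\|\phi-d\beta\|_p\le\tfrac12\|\phi\|_p+2K\|d\phi\|_p .
\]
\end{proposition}

\begin{proof}
For $j\in\mathbb Z$ and $u>0$, put
\[
a_j=\mu_{2^j}(\phi),\qquad G_u=\sum_{j\in\mathbb Z}a_j\one_{(0,u2^j)}.
\]
We have $G_1(s)\le\sum_{i\ge0}\mu_{2^is}(\phi)$ and $G_u(s)=G_1(s/u)$. Since $\sum_{i\ge0}2^{-i/p}<4$, it follows that
\begin{equation}\label{hardy}
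\|G_u\|_p\le4u\|\phi\|_p\qquad(u\ge1).
\end{equation}

\emph{Step 1: splitting into windows.}
Let $w_j=\phi_{(a_{j+N},\,a_j]}$. Only finitely many $w_j$ are non-zero. Each non-zero singular value of $\phi$ lies in exactly $N$ of these intervals, so
\[
\sum_jw_j=N\phi.
\]
By (S2),
\begin{equation}\label{window}
\|w_j\|_\infty\le a_j,\qquad\rk w_j\le L2^j,\qquad\|w_j\|_1\le\sum_{i=0}^{N-1}2^{j+i+1}a_{j+i}.
\end{equation}

\emph{Step 2: the coboundaries of the windows.}
We have $\mu_s(dw_j)\le Ka_j$ for all $s$. By \eqref{rankd}, $\mu_s(dw_j)=0$ for $s\ge KL2^j$. Write $\phi=x+w_j+z$, with $\rk x\le2^j$ and $\|z\|_\infty\le a_{j+N}$. If $s\ge2K2^j$, then $\rk dx\le s/2$, and so
\[
\mu_s(dw_j)\le\mu_{s/2}(d\phi)+Ka_{j+N}.
\]
Each $s$ lies in at most $N$ of the intervals $[2K2^j,KL2^j)$. Therefore
\[
\sum_j\mu_s(dw_j)\le KG_{2K}(s)+KG_K(s)+N\mu_{s/2}(d\phi).
\]
By \eqref{hardy},
\begin{equation}\label{first}
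\Big\|\sum_j\mu(dw_j)\Big\|_p\le12K^2\|\phi\|_p+2N\|d\phi\|_p.
\end{equation}

\emph{Step 3: truncating the primitives.}
Let $b_j=hw_j$. Since $\int_0^\infty\mu_r(b_j)\,dr\le K\|w_j\|_1$, there is $r_j\in[L2^j,L^22^j]$ with
\begin{equation}\label{pigeon}
r_j\,\mu_{r_j}(b_j)\le\frac{K\|w_j\|_1}{\log L}.
\end{equation}
Define
\[
\beta_j=(b_j)_{(\mu_{r_j}(b_j),\infty)},\qquad\beta=\frac1N\sum_j\beta_j.
\]
Then $\|\beta_j\|_\infty\le Ka_j$ and $\rk\beta_j\le r_j\le L^22^j$. So $\mu(\beta)\prec\frac KNG_{L^2}$, and \eqref{hardy} gives $\|\beta\|_p\le L^2\|\phi\|_p$.

\emph{Step 4: the error.}
Put $y_j=w_j-d\beta_j$. By \eqref{rankd}, $\rk y_j\le L2^j+Kr_j\le2Kr_j$. On the other hand,
\[
y_j=h\,dw_j+Tw_j+d(b_j-\beta_j).
\]
By \eqref{rankcut} and \eqref{hmaj},
\begin{equation}\label{three}
\mu(y_j)\prec K\mu(dw_j)+\mu(Tw_j)\one_{(0,2Kr_j)}+K\mu_{r_j}(b_j)\one_{(0,2Kr_j)}.
\end{equation}
The first term is handled by \eqref{first}.

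For the second term, $\mu_s(Tw_j)\le Ka_j$ for all $s$. For $s\ge2^j$ we also have
\[
\mu_s(Tw_j)\le s^{-1/2}\|Tw_j\|_2\le2^{-j/2}L^{-3}(L2^j)^{1/2}a_j\le L^{-2}a_j.
\]
So the second term is at most
\[
f_j=Ka_j\one_{(0,2^j)}+L^{-2}a_j\one_{(0,2KL^22^j)}.
\]
By \eqref{hardy},
\begin{equation}\label{second}
\Big\|\sum_jf_j\Big\|_p\le12K\|\phi\|_p.
\end{equation}

For the third term, compress its support to $(0,2KL2^j)$ while keeping its integral. This can only increase it in the order $\prec$. By \eqref{pigeon}, the third term is therefore $\prec g_j$, where
\[
g_j=\frac{K^2}{\log L}\cdot\frac{\|w_j\|_1}{L2^j}\,\one_{(0,2KL2^j)}.
\]
By \eqref{window},
\[
\sum_jg_j\le\frac{K^2}{\log L}\sum_{i=0}^{N-1}\frac{2^{i+1}}{L}\,G_{2KL2^{-i}}.
\]
Each of the $N$ summands has norm at most $16K\|\phi\|_p$, and $\log L=N\log2$. Hence
\begin{equation}\label{third}
\Big\|\sum_jg_j\Big\|_p\le24K^3\|\phi\|_p.
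\end{equation}

Finally, $N(\phi-d\beta)=\sum_jy_j$. By (S3) and \eqref{three},
\[
\mu\Big(\sum_jy_j\Big)\prec\sum_j\big(K\mu(dw_j)+f_j+g_j\big).
\]
Now \eqref{first}, \eqref{second} and \eqref{third} give
\[
N\|\phi-d\beta\|_p\le48K^3\|\phi\|_p+2KN\|d\phi\|_p.
\]
Divide by $N=96K^3$.
\end{proof}

\begin{corollary}\label{dual}
Let $1\le p\le2$. For every $\phi\in C^k(L^p(\N))$ and every functional $\Lambda$ on this space with $\|\Lambda\|\le1$,
\begin{equation}\label{dualineq}
\Lambda(\phi)\le\big(\tfrac12+L^2\|\Lambda\circ d\|\big)\|\phi\|_p+2K\|d\phi\|_p.
\end{equation}
Moreover, $\inf_\beta\|\phi-d\beta\|_p\le4K\|d\phi\|_p$.
\end{corollary}

\begin{proof}
For simple $\phi$, write $\Lambda(\phi)=\Lambda(\phi-d\beta)+\Lambda(d\beta)$ with $\beta$ from Proposition \ref{key}. The general case of \eqref{dualineq} follows by continuity.

Let $D$ be the infimum in the second claim. Choose $\Lambda$ of norm at most $1$ with $\Lambda\circ d=0$ and $\Lambda(\phi)=D$. Apply \eqref{dualineq} to cochains $\phi-d\beta$ whose norms tend to $D$. This gives $D\le\frac12D+2K\|d\phi\|_p$.
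\end{proof}

\subsection{Arbitrary isometric representations}

\begin{theorem}\label{abstract}
If there is a $(K,2^{-288K^3})$-homotopy in degree $k$, then $H^k(X,\pi)=0$ for every $1\le p\le2$, every $\M$, and every isometric representation $\pi$ on $L^p(\M)$.
\end{theorem}

\begin{proof}
Note that $2^{-288K^3}=L^{-3}$. Suppose first that $p=2$. If $\alpha$ is a cocycle, then so is $T\alpha=\alpha-dh\alpha$. Since $\|T\|<1$, we get $\alpha=dh\sum_{i\ge0}T^i\alpha$.

Now let $p<2$. By Lemma \ref{auto} we may assume that $\Gamma$ acts on $\M$ by automorphisms. It then acts on the core $(\N,\Tr)$ preserving the trace. Suppose that $H^k(X,\pi)\ne0$, and apply Lemma \ref{ekeland} with $q=p$ and $\eta=1/(4L^2)$. By \eqref{adjoint}, we obtain a cocycle $\phi\in C^k(L^p(\M))$ and a cochain $\psi\in C^k(L^{p'}(\M))$ with
\[
\|\phi\|_p=\|\psi\|_{p'}=\int\operatorname{Re}\tr(\psi^*\phi)=1,\qquad(k+1)\|\partial\psi\|_{p'}\le\eta.
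\]
Let $\phi_R=[\phi]_R\in C^k(L^p(\N))$, where the truncation is applied to each value. By Lemma \ref{trunc}, as $R\to\infty$,
\[
\|\phi_R\|_p=(\log R)^{1/p},\qquad\|d\phi_R\|_p=O(1).
\]
We will find functionals $\Lambda_R$ on $C^k(L^p(\N))$, of norm at most $1$, with
\begin{equation}\label{transfer}
\Lambda_R(\phi_R)=\|\phi_R\|_p,\qquad\|\Lambda_R\circ d\|\le\eta+o(1).
\end{equation}
Then \eqref{dualineq}, divided by $(\log R)^{1/p}$, gives $1\le\frac12+\frac14+o(1)$, a contradiction. Write $\phi=u|\phi|$ for the polar decomposition of each value.

If $p>1$, equality in H\"older's inequality gives $\psi=u|\phi|^{p-1}$. Its truncation as an element of $L^{p'}(\M)$ is $[\psi]_R=u|\phi_R|^{p-1}$. Set
\[
\Lambda_R(x)=(\log R)^{-1/p'}\int\operatorname{Re}\Tr\big([\psi]_R^*\,x\big).
\]
This is the norming functional of $\phi_R$. There are finitely many orbits of simplices and the links are finite, so Lemma \ref{trunc} gives $\|\partial[\psi]_R-[\partial\psi]_R\|_{p'}=O(1)$. Together with \eqref{adjoint}, this proves \eqref{transfer}.

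If $p=1$, then $\psi$ takes values in the unit ball of $\M\subset\N$. At each simplex, the vector $\xi=|\phi|^{1/2}\in L^2(\M)$ satisfies $\operatorname{Re}\langle\psi^*u\xi,\xi\rangle=\|\xi\|^2$. As $\psi^*u$ is a contraction, $\psi^*u\xi=\xi$. Hence $\psi^*\phi=|\phi|$, and so $\psi^*\phi_R=|\phi_R|$. By \eqref{adjoint}, the functional $\Lambda_R(x)=\int\operatorname{Re}\Tr(\psi^*x)$ satisfies \eqref{transfer}.
\end{proof}

\section{Local criteria for vanishing}\label{local}

It remains to produce homotopies whose error $\varepsilon$ tends to $0$ with $\lambda$ while $K$ stays bounded. In the two-sided case this is Garland's identity \cite{Gar,BS,Opp}.

\begin{lemma}\label{twosided}
If the links of the $(k-1)$-simplices are two-sided $\lambda$-expanders, then $h=\partial$ is a $(2k+2,(k+1)\lambda)$-homotopy in degree $k$.
\end{lemma}

\begin{proof}
Put $\phi_\tau(v)=\phi(v\tau)$. For $\sigma=(v_0,\dots,v_k)$ we have
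\begin{align*}
\partial d\phi(\sigma)&=\phi(\sigma)-\sum_i(-1)^i\,\mathbb E_{v|\sigma}\phi(v\sigma_i),\\
d\partial\phi(\sigma)&=\sum_i(-1)^i\,\mathbb E_{v|\sigma_i}\phi(v\sigma_i).
\end{align*}
Therefore
\[
T\phi(\sigma)=\sum_{i=0}^k(-1)^i\big((A_{\sigma_i}-M_{\sigma_i})\phi_{\sigma_i}\big)(v_i).
\]
Each summand has supremum norm at most $2\|\phi\|_\infty$. For Hilbert coefficients, \eqref{fubini} shows that it has $L^2$ norm at most $\lambda\|\phi\|_2$. Finally, $\partial$ is a contraction.
\end{proof}

In the partite case we use almost commuting projections, in the manner of Dymara and Januszkiewicz \cite{DJ}.

\begin{lemma}\label{partite}
Assume condition \textup{(b)} of Theorem \ref{main}, with some $\lambda\le\frac1{2n}$ in place of $\lambda_n'$. Then there is a $(K_n,C_n\lambda)$-homotopy in each degree $1\le k\le n-1$, where $K_n$ and $C_n$ depend only on $n$.
\end{lemma}

\begin{proof}
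Let the types be $0,\dots,n$, and let $V$ be the space of equivariant $E$-valued functions on unordered $n$-simplices. For a non-empty set or tuple of types $I$, let $V_I\subset V$ consist of the functions that depend only on the face of type $I$. Averaging over the $n$-simplices containing that face is a contractive projection $P_I$ onto $V_I$. Write $E_i=P_{\{0,\dots,n\}\setminus\{i\}}$ and $F_i=1-E_i$.

A $j$-cochain is the same as an alternating family $(\phi_I)$, indexed by $(j+1)$-tuples of types, with $\phi_I\in V_I$. Its norm is the $\ell^q$ average of the norms $\|\phi_I\|_q$ over tuples of distinct types. The differential is the coboundary of the simplex $\{0,\dots,n\}$, which makes sense for all alternating $V$-valued families.

Put $Q_i=E_iF_{i-1}\cdots F_0$ and $Q=F_n\cdots F_0$, so that $\sum_iQ_i=1-Q$. Define
\[
(h_0\phi)_J=\sum_iQ_i\phi_{iJ},\qquad(h\phi)_J=P_J(h_0\phi)_J.
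\]
Coning off at any vertex $i$ is a contracting homotopy of the simplex. Hence $dh_0+h_0d=1-Q$, and
\[
T=Q+d(h_0-h)+(h_0-h)d.
\]
The norms of $h$ and $T$ are bounded in terms of $n$, for every $E$ and every $q$.

Now let $E$ be a Hilbert space. Below, implicit constants depend only on $n$. The hypothesis on one-dimensional links says that $\|E_iE_l-E_i\wedge E_l\|\le\lambda$ for $i\ne l$. In particular $\|[E_i,E_l]\|\le2\lambda$.

If $I$ has $k+1\le n$ entries, choose $l\notin I$. Then $F_l\phi_I=0$. Moving $F_l$ to the right in $Q$ gives $\|Q\phi_I\|=O(\lambda)\|\phi_I\|$. Similarly, in any degree and for every $l\notin J$,
\begin{equation}\label{almost}
\|F_lQ_i\phi_{iJ}\|=O(\lambda)\|\phi_{iJ}\|.
\end{equation}
Indeed, $F_iQ_i=0$, while $F_l\phi_{iJ}=0$ for $l\ne i$.

To finish we use the standard gap estimate of \cite{FNW}. The bound on the angle between $E_i$ and $E_l$ gives $(F_i+F_l)^2\ge(1-\lambda)(F_i+F_l)$, that is,
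\[
F_iF_l+F_lF_i\ge-\lambda(F_i+F_l).
\]
So $H=\sum_{l\notin J}F_l$ satisfies $H^2\ge(1-n\lambda)H\ge\frac12H$. The connectivity hypothesis makes every link gallery connected, so $\ker H=V_J$. It follows that
\[
\|(1-P_J)v\|^2\le2\sum_{l\notin J}\|F_lv\|^2\qquad(v\in V).
\]
With \eqref{almost}, this gives $\|h_0-h\|=O(\lambda)$ on cochains of degrees $k$ and $k+1$. Hence $\|T\|=O(\lambda)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
In case (a), take $K=2k+2$. Then $(k+1)\lambda_k\le2^{-2304(k+1)^3}=2^{-288K^3}$, so Lemma \ref{twosided} and Theorem \ref{abstract} apply. In case (b), choose $\lambda_n'\le\frac1{2n}$ with $C_n\lambda_n'\le2^{-288K_n^3}$, and use Lemma \ref{partite} instead.
\end{proof}

\begin{remark}\label{multi}
The proof of case (a) is unchanged if distinct simplices are allowed to have the same vertices. Links are then multigraphs, and $\mathbb E_{v|\sigma}$ is the weighted average over the simplices of which $\sigma$ is a facet.
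\end{remark}

\begin{proof}[Proof of Corollary \ref{cheeger}]
Apply the second claim of Corollary \ref{dual} with $\Gamma$ trivial, $\N=\mathbb C$ and $p=1$, and take real parts. By \eqref{fubini}, the total mass of $\Sigma(j)$ does not depend on $j$, so normalizing it does not change the constant. In case (a), $4K=8(k+1)$.
\end{proof}

For the remaining proofs, note that the chain spaces $C_j(X;\mathbb C)$ are projective $\mathbb C\Gamma$-modules, since stabilizers are finite. If $X$ is simply connected, then $C_2\to C_1\to C_0\to\mathbb C$ is the beginning of a projective resolution. Hence $H^1(\Gamma,\pi)=H^1(X,\pi)$, and $H^2(\Gamma,\pi)$ embeds in $H^2(X,\pi)$.

\begin{proof}[Proof of Corollary \ref{random}]
Choose $0<\eta<\min(3\delta-1,\frac12)$, and include each relator independently with probability $m^{-2+\eta}$. By \cite[Proposition 7.5]{LS}, with probability tending to $1$ the links of the Cayley complex are two-sided $O(m^{-\eta/2})$-expanders. Theorem \ref{main} and Remark \ref{multi} then give $H^1(\Gamma,\pi)=0$ for all the representations in question, which is the fixed point property. This presentation can be coupled with the one at density $\delta$ so that, with probability tending to $1$, the latter contains all its relators. The fixed point property passes to quotients.
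\end{proof}

\begin{proof}[Proof of Corollary \ref{farb}]
Let $\Gamma$ act on an acyclic complex $Y$ of dimension at most $k$. Let $\mathcal E_j$ be the space of $\ell^1$ chains of $Y$ of degree $j$. It is an $L^1$ space with an isometric action, and the boundary map $\partial_Y:\mathcal E_j\to\mathcal E_{j-1}$ is bounded.

By projectivity there is an equivariant chain map $C_*(X;\mathbb C)\to C_*(Y;\mathbb C)$ that preserves the augmentation. It yields cochains $c_j\in C^j(\mathcal E_j)$ with $dc_j=\partial_Yc_{j+1}$ and $c_{k+1}=0$, where each value of $c_0$ has sum $1$.

Suppose that $c_{j+1}=0$ for some $1\le j\le k$. Then $c_j$ is a cocycle, so $c_j=db$ by Theorem \ref{main}. Replace $c_j$ by $0$ and $c_{j-1}$ by $c_{j-1}-\partial_Yb$. This preserves all the relations above. After $k$ steps we have $dc_0=0$. As $X$ is connected, $c_0$ is constant, and its value is a non-zero invariant summable function on the vertices of $Y$. Its support is a union of finite orbits.
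\end{proof}

\begin{proof}[Proof of Corollary \ref{stable}]
The group $\Gamma$ is finitely presented, since $X$ is simply connected. We use the criterion of \cite[Theorem 5.1 and Remark 5.2]{DGLT}, see also \cite{GG}. Fix unitarily invariant, submultiplicative norms on the matrix algebras. An asymptotic unitary representation of $\Gamma$ induces, by conjugation, an isometric representation on the Banach ultraproduct of these algebras. The criterion states that $\Gamma$ is stable for the given norms if $H^2(\Gamma,\cdot)$ vanishes for all these representations.

The Schatten $p$-norms, including the trace norm, are unitarily invariant and submultiplicative. By theorems of Groh \cite{Gro} for $p=1$ and Raynaud \cite{Ray} in general, an ultraproduct of non-commutative $L^p$ spaces is isometric to $L^p(\M)$ for some $\M$. So Theorem \ref{main} with $k=2$ gives the required vanishing.
\end{proof}

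\end{document}
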